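\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{problem}{Problem}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Rat}{\operatorname{Rat}}
\newcommand{\nper}{n_{\mathrm{per}}}
\newcommand{\nring}{n_{\mathrm{ring}}}
\newcommand{\ncurve}{n_{\mathrm{curve}}}

\begin{document}

\title{The number of degenerate Herman rings of a rational map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a rational map of degree $d$ has at most $d-2$ cycles of
degenerate Herman rings, and that each of them counts twice in the
Fatou--Shishikura inequality. The bound is attained in every degree.
This answers a question of Eremenko.
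\end{abstract}

\maketitle

\section{Introduction}

The study of invariant curves of rational maps goes back to Fatou
\cite{F}. Call a Jordan curve a \emph{rotation curve} of a rational map
$R$ if some iterate of $R$ preserves it and is topologically conjugate
on it to an irrational rotation. Siegel disks and Herman rings are
foliated by rotation curves, and may be bounded by them. A rotation
curve which lies in the Julia set and is not a boundary component of a
Siegel disk or Herman ring is called a degenerate Herman ring, or a
\emph{Herman curve}.

Blaschke products provide Herman curves which are round circles. Yang
\cite{Y} constructed smooth ones which are not round, and Lim \cite{L1}
constructed quasicircles passing through critical points of prescribed
types. Eremenko \cite{E} asked whether a rational map can have only
finitely many degenerate Herman rings, and whether their number can be
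estimated in terms of the degree.

For true Herman rings the answer is due to Shishikura \cite{Sh}, who
cuts the sphere along the rings and fills the holes with Siegel disks.
A quasicircle with quasisymmetrically linearizable dynamics can be
traded for a ring by a similar surgery (see \cite{L2}, \S 1.2). A
general Herman curve offers no room for an interpolation, and neither
the curve nor the linearization is assumed to have any regularity. It
also carries no periodic point whose multiplier could be perturbed.

Our approach comes from Avila's work \cite{A} on structural stability.
He replaces the finite dimensional space of rational perturbations by
the vector fields holomorphic near the Julia set. Runge's Theorem
supplies many of those. Their poles are cut off in a region to which
orbits do not keep returning, and the resulting quasiregular maps, which
he calls tame, behave like holomorphic ones.

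We apply this idea on the bordered Riemann surface obtained by cutting
the sphere along the curves. However wild a curve is, each of its sides
becomes an analytic circle, and unless a critical point interferes the
return map to this circle is an analytic diffeomorphism. Runge's Theorem
on the double of the surface gives a vector field which turns all those
circles at once. We put its poles at points whose orbits leave the part
of the surface under consideration. The perturbation moves the two sides
of a curve in opposite directions, so it does not define a map of the
sphere. It does create an attracting orbit on each side, and we show
that each of those orbits attracts a critical value.

Let $\nring(R)$ and $\ncurve(R)$ be the numbers of cycles of Herman
rings and of Herman curves. Let $\nper(R)$ be the total number of
attracting cycles, irrationally indifferent cycles and cycles of
attracting petals at parabolic points.

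\begin{thm}[see Corollaries \ref{first} and \ref{second}] \label{main}
If $R$ is a rational map of degree $d \geq 2$, then
\begin{equation} \label{fs}
\nper(R)+2\nring(R)+2\ncurve(R) \leq 2d-2
\end{equation}
and
\begin{equation} \label{dtwo}
\nring(R)+\ncurve(R) \leq d-2.
\end{equation}
\end{thm}

There is no assumption on the periods, the rotation numbers or the
regularity of the curves, and they may contain critical points. In
particular a Julia set contains only finitely many rotation curves, and
a quadratic rational map has no Herman curve. Round circles are excluded
from the definition in \cite{E}. The bound is optimal with either
convention.

\begin{thm}[see the Appendix] \label{sharp}
For every $d \geq 3$ there is a rational map of degree $d$ with $d-2$
invariant Herman curves, none of which is a round circle.
\end{thm}

Without the term $\ncurve$, both inequalities are Shishikura's
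\cite{Sh}; see \cite{Ep} for a refined count of periodic orbits and
\cite{FSY} for a recent restriction on Herman rings. We know of no
earlier proof that $\ncurve(R)$ is finite. Besides the idea of \cite{A},
we borrow from \cite{Sh} the plan of cutting along invariant curves and
of making indifferent cycles attracting by a quasiregular perturbation.
The passage from an invariant continuum to an analytic circle map by
uniformization comes from Ghys \cite{G}, Herman \cite{H1} and
P\'erez-Marco \cite{PM}.

The counting argument works for more general invariant sets than curves,
and we present it in that form (Theorem \ref{count}). The examples are
built in the Appendix, by applying the Douady--Ghys surgery to a
transcendental map with infinitely many invariant circles.

\subsection{Notation and definitions}

Throughout, $R$ belongs to the space $\Rat_d$ of rational maps of degree
$d \geq 2$ of the sphere $\overline \C$. Its Julia and Fatou sets are
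$J(R)$ and $F(R)$. Superattracting cycles count as attracting. A
rotation domain is a Siegel disk or a Herman ring.

A finitely connected domain $U \subsetneq \overline \C$, none of whose
complementary components is a point, is conformally equivalent to a
domain bounded by disjoint round circles (Koebe). So it is the interior
of a compact bordered Riemann surface $\hat U$. We call the boundary
circles of $\hat U$ the \emph{ends} of $U$, and give them the boundary
orientation. A \emph{collar} of an end is the intersection with $U$ of a
neighborhood of that end in $\hat U$. If the components of an open set
$X$ are of this kind, $\hat X$ is the disjoint union of the surfaces
$\hat U$.

The rotation number of a (lifted) circle homeomorphism is continuous and
non-decreasing as a function of the map. If $g_1<g_2$ and one of the two
rotation numbers is irrational, then they are different (\cite{KH},
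\S 11.1). We refer to this as strict monotonicity.

Runge's Theorem is used in the form due to Behnke and Stein. Let $E$ be
a compact subset of an open Riemann surface, and assume that no
component of its complement is relatively compact. Then a function
holomorphic near $E$ is a uniform limit on $E$ of functions holomorphic
on the whole surface. An open Riemann surface also carries a holomorphic
vector field with any prescribed finite divisor of zeros. For both facts
see \cite{Fo}, Chapter 3.

\section{Cutting along invariant sets}

We need the following standard facts (see \cite{B}, \cite{Mi}). If an
open set $U$ meets $J(R)$, then $R^k(U) \supset J(R)$ for all large $k$.
A periodic component of $F(R)$ is either a rotation domain or an
attracting or parabolic basin, and in the second case its return map has
degree at least two. The preimage of a continuum has at most $d$
components, and each is mapped onto that continuum.

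\subsection{Cuts}

A compact set $K$ with $R(K) \subset K$ will be called a \emph{cut} if

\begin{itemize}
\item $K$ has finitely many components, none of which is a point,
\item $X=\overline \C \setminus K$ is disconnected,
\item every component of $X$ meets $J(R)$.
\end{itemize}

If $U$ is a component of $X$, each complementary component of $U$
contains a component of $K$. So $\hat X$ is defined. We say that ends
$S_0,\dots,S_{p-1},S_p=S_0$ of $X$ form a \emph{regular cycle} if, for
each $j$, the restriction of $R$ to a collar of $S_j$ extends to a
homeomorphism from a neighborhood of $S_j$ in $\hat X$ onto a
neighborhood of $S_{j+1}$. By Schwarz reflection the extension is
analytic, and gives an orientation preserving analytic diffeomorphism
$S_j \to S_{j+1}$. Different regular cycles have no end in common.

Let $X_n=R^{-n}(X)$. Then $X_{n+1} \subset X_n$, each component of
$X_{n+1}$ is mapped properly onto a component of $X_n$, and $R^{-n}(K)$
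is again a cut. A periodic orbit which meets $X$ is contained in every
$X_n$. An end in a regular cycle has, for each $n$, a collar contained
in $X_n$. Thus a regular cycle of ends of $X$ is also one of $X_n$.

Until Theorem \ref{count} we fix a cut, finitely many regular cycles of
ends, and finitely many non-repelling periodic orbits in $X$. Those ends
and periodic points will be called \emph{marked}. Let $Y_n$ be the union
of the components of $X_n$ which have a marked end or contain a marked
point. Then $Y_{n+1} \subset Y_n$, and $R$ maps each component of
$Y_{n+1}$ properly onto a component of $Y_n$.

The next lemma finds a place for the poles of our vector fields.

\begin{lemma} \label{hole}
There exists $n$ such that every component $U$ of $Y_n$ contains a
closed disk $B_U$ with the following property. For some $k=k(U) \geq 0$,
$$
R^j(B_U) \subset Y_{n+1} \quad (0 \leq j<k), \qquad
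R^k(B_U) \subset X_{n+1} \setminus Y_{n+1}.
$$
\end{lemma}

\begin{proof}
Let $U_1,\dots,U_l$ be distinct components of some $X_i$. For large
$k \geq i$, each $R^k(U_j)$ contains $J(R)$, so it meets at least two
components of $X$. Hence $X_k$ has at least $2l$ components. The number
of components of $Y_k$ is bounded independently of $k$. So we can choose
$n$ such that the open set $W=X_{n+1} \setminus Y_{n+1}$ is not empty.

Both $W$ and $U$ meet $J(R)$, so some $b \in U$ has an iterate in $W$.
Let $R^k(b)$ be the first one. The earlier iterates lie in $X_{n+1}$,
which is backward invariant, hence in $Y_{n+1}$. Take for $B_U$ a small
disk around $b$.
\end{proof}

We fix such an $n$ and write $Y=Y_n$, $Y'=Y_{n+1}$ and $B=\bigcup B_U$.
The set $B$ is compact and contains no marked point.

\subsection{Tame perturbations}

Let $H$ be a diffeomorphism of $\hat Y$ which preserves each component
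and each end, fixes the marked points, and is holomorphic on
$Y \setminus B$. Consider the quasiregular map
$$
\tilde R=R \circ H:H^{-1}(Y') \to Y.
$$
A point of $Y$ \emph{escapes} if its orbit under $\tilde R$ is defined
only for finitely many steps. Adapting the terminology of \cite{A}, we
call $\tilde R$ a \emph{tame perturbation} if every point of $B$
escapes.

A tame perturbation is proper. It maps each component of its domain onto
a component of $Y$ as a branched covering, branched only over critical
values of $R$. Each of its iterates is holomorphic near each
non-escaping point. Finally, it extends analytically to the marked ends,
by diffeomorphisms, and permutes them as $R$ does.

\begin{lemma} \label{notid}
No iterate of a tame perturbation is the identity on a marked end.
\end{lemma}

\begin{proof}
If $\tilde R^q$ is the identity on a marked end, it is the identity on a
collar. So the interior $Z$ of the set of fixed points of $\tilde R^q$
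in $Y$ is not empty. Let $z_i \in Z$ converge to $z \in Y$. Since
$\tilde R^q$ is proper and $\tilde R^q(z_i)=z_i$, the $z_i$ stay in a
compact subset of its domain. Thus $z$ is fixed by $\tilde R^q$. In
particular $z$ does not escape, so $\tilde R^q$ is holomorphic near $z$,
and $z \in Z$ by the identity theorem. Therefore $Z$ contains a whole
component $U$ of $Y$. This is impossible because $B_U$ escapes.
\end{proof}

By an \emph{attractor} of $\tilde R$ we mean one of the following:

\begin{itemize}
\item[(a)] a marked periodic orbit which is attracting for $\tilde R$,
\item[(b)] a cycle of attracting petals at a marked periodic orbit which
is parabolic for $\tilde R$,
\item[(c)] a periodic orbit of $\tilde R$ on the marked ends, with
multiplier in $(0,1)$.
\end{itemize}

Its \emph{basin} is the set of non-escaping points of $Y$ whose orbit
converges in $\hat Y$ to the periodic orbit, through the given petals in
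case (b). Basins are backward invariant, and different attractors have
disjoint basins.

We do not have to straighten $\tilde R$, because Fatou's classical
argument applies to it directly.

\begin{lemma} \label{fatou}
The basin of an attractor of a tame perturbation contains a critical
value of $R$. This value can be found in a component $U$ of $Y$ such
that $\hat U$ meets the periodic orbit of the attractor.
\end{lemma}

\begin{proof}
Let $A$ be the basin. Let $x_0,x_1,\dots,x_q=x_0$ be the periodic orbit,
where $q$ is the period (of the petals, in case (b)), and let
$\rho=D\tilde R^q(x_0)$. Let $U_j$ be the component of $Y$ with
$x_j \in \hat U_j$. Suppose that no $A \cap U_j$ contains a critical
value of $R$. In case (a) this implies $\rho \neq 0$.

Define domains $\Delta_0 \subset \Delta$ and an automorphism $L$ of
$\Delta$ as follows:

\begin{itemize}
\item[(a)] $\Delta=\C$, $L(\zeta)=\rho\zeta$, and $\Delta_0$ is a small
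disk centered at $0$,
\item[(b)] $\Delta=\C$, $L(\zeta)=\zeta+1$, and $\Delta_0$ is a far
right half-plane,
\item[(c)] $\Delta$ is the upper half-plane, $L(\zeta)=\rho\zeta$, and
$\Delta_0$ is the upper half of a small disk centered at $0$.
\end{itemize}

The inverse of a Koenigs or Fatou coordinate is a univalent map
$\psi:\Delta_0 \to A \cap U_0$ such that
$\tilde R^j(\psi(\Delta_0)) \subset U_j$ and
\begin{equation} \label{lin}
\tilde R^q \circ \psi=\psi \circ L.
\end{equation}
In case (c) we use that the Koenigs coordinate of a real analytic germ
is real, so it matches a half-disk with a one-sided neighborhood of
$x_0$.

The simply connected domains $\Delta_k=L^{-k}(\Delta_0)$ increase to
$\Delta$. Assume that $\psi$ has been extended to a holomorphic map
$\Delta_k \to A \cap U_0$ satisfying (\ref{lin}). We construct, for
$j=q,q-1,\dots,0$, holomorphic maps
$\psi_j:\Delta_{k+1} \to A \cap U_j$ which agree with
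$\tilde R^j \circ \psi$ on $\Delta_k$. Start with $\psi_q=\psi \circ L$.
Since $\psi_{j+1}$ omits the critical values, it has a lift $\psi_j$
under $\tilde R$ which agrees with $\tilde R^j \circ \psi$ on
$\Delta_k$. The lift takes values in $A$ by backward invariance, and in
$U_j$ by connectedness. It is holomorphic because $\tilde R$ is
holomorphic near $A$. The map $\psi_0$ extends $\psi$ and satisfies
(\ref{lin}). By induction we obtain a non-constant holomorphic map
$$
\psi:\Delta \to A \cap U_0 \subset U_0 \setminus B_{U_0}.
$$
In cases (a) and (b) this contradicts Liouville's Theorem.

In case (c), realize $\hat U_0$ inside the closed unit disk so that the
end through $x_0$ is the unit circle. Then $\tilde R^q$ extends from a
collar to a univalent map $G$ of a neighborhood of the unit circle,
preserving the circle. The map $\psi|\Delta_0$ extends to a holomorphic
map $\chi$ of a disk around $0$, which sends real points to the circle
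and satisfies $G \circ \chi=\chi \circ L$. Let $I \subset \R$ be a
compact interval around $0$. For large $k$, the map
$G^{-k} \circ \chi \circ L^k$ is holomorphic on a thin rectangle $Q$
around $I$, sends $I$ to the circle, and equals $\chi$ near $0$. So it
equals $\psi$ on $Q \cap \Delta$.

Thus $\psi$ extends continuously to $\R$, with values in the unit
circle. By reflection it extends to a meromorphic function on $\C$ which
maps the lower half-plane outside the unit disk. This function is not
constant and omits $B_{U_0}$, again a contradiction.
\end{proof}

\subsection{Vector fields}

Fix an integer $M \geq 2$ which exceeds the multiplicity of each marked
parabolic point as a fixed point of any iterate of $R$.

\begin{lemma} \label{runge}
Let $U$ be a component of $Y$ and let $b$ be an interior point of $B_U$.
There is a vector field $v$, holomorphic on $\hat U \setminus \{b\}$ up
to and across the ends, such that
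\begin{itemize}
\item on each end, $v$ is tangent and points in the positive direction,
\item $v(x)=0$ and $\operatorname{Re} Dv(x)<0$ at each marked
irrationally indifferent point $x \in U$,
\item $v$ vanishes to order at least $M$ at the other marked points of
$U$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Sigma$ be the double of $\hat U$, let $\sigma$ be its
antiholomorphic involution, and let
$\Sigma^*=\Sigma \setminus \{b,\sigma(b)\}$. Let $P_1$ consist of the
marked irrationally indifferent points of $U$ and their mirror images.
Let $P_2$ consist of the other marked points of $U$ and their mirror
images. Let $E$ be the union of $P_1$, $P_2$ and the ends of $U$. The
set $\Sigma \setminus E$ has two components, one containing $b$ and the
other $\sigma(b)$. So Runge's Theorem applies to $E \subset \Sigma^*$.

Choose a holomorphic vector field $e$ on $\Sigma^*$ with simple zeros on
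$P_1$, zeros of order $M$ on $P_2$, and no other zeros. Define a
holomorphic vector field $v_0$ near $E$ as follows. Near each end it is
the extension of a positive analytic tangent field. Near each point of
$P_1$ it is $-z\,\partial/\partial z$ in a chart centered at the point.
Near $P_2$ it is zero. The function $v_0/e$ is holomorphic near $E$. Let
$u$ be holomorphic on $\Sigma^*$ and close to $v_0/e$ on $E$, and put
$$
v=\frac 12 \left (ue+\sigma_*(ue) \right ).
$$
This field is holomorphic on $\Sigma^*$ and invariant under $\sigma$, so
it is tangent to the ends, where it is close to $v_0$. It vanishes to
order at least $M$ on $P_2$. It vanishes on $P_1$, with derivative close
to $-1$.
\end{proof}

In each component $U$, multiply $v$ by a smooth function which vanishes
near $b$ and equals $1$ outside a compact subset of the interior of
$B_U$. We get a smooth vector field on the compact surface $\hat Y$,
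tangent to the boundary. Let $H_t$ be its flow, and let
$R_t=R \circ H_t$.

\begin{lemma} \label{tame}
There exists $\varepsilon>0$ such that $R_t$ is a tame perturbation for
$0<t<\varepsilon$. The marked orbits which are attracting or
irrationally indifferent for $R$ are attracting for $R_t$. The marked
parabolic orbits remain parabolic, with the same number of cycles of
attracting petals.
\end{lemma}

\begin{proof}
For small $t$, trajectories starting outside $B$ stay where the field is
holomorphic, so $H_t$ is holomorphic on $Y \setminus B$. The inclusions
of Lemma \ref{hole} place compact sets in open sets. Hence for small $t$
we have $H_t(R_t^j(B_U)) \subset Y'$ for $j<k(U)$, while
$H_t(R_t^{k(U)}(B_U))$ is disjoint from $Y'$. So $B$ escapes.

At a marked point $x$ we have $H_t(x)=x$ and $DH_t(x)=e^{tDv(x)}$. This
gives the second assertion. At a parabolic point, $H_t(z)=z+O(z^M)$ in a
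centered chart. By the choice of $M$, the attracting directions and the
way they are permuted do not change.
\end{proof}

\begin{lemma} \label{lock}
For each marked cycle of ends, the set of $t \in (0,\varepsilon)$ such
that $R_t$ has an attractor on that cycle is open and dense.
\end{lemma}

\begin{proof}
Openness is clear. Let $g_t:\R \to \R$ be lifts of the return map of
$R_t$ to one end of the cycle, identified analytically with $\R/\Z$.
They are increasing diffeomorphisms, analytic in $(t,x)$. Since $v$ is
positive on all ends, $\partial_t g_t>0$.

By continuity and strict monotonicity, any parameter interval contains
some $t_0$ at which the rotation number is a rational number $p/q$. Let
$$
\phi(t,x)=g_t^q(x)-x-p.
$$
The periodic function $\phi(t_0,\cdot)$ has a zero, and by Lemma
\ref{notid} it does not vanish identically. So it has a zero $x_0$ such
that it is positive just to the left of $x_0$ or negative just to the
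right of $x_0$.

Since $\partial_t \phi>0$, the zero set of $\phi$ near $(t_0,x_0)$ is an
analytic graph $t=\tau(x)$. Either $\tau<t_0$ just to the left of $x_0$,
or $\tau>t_0$ just to the right. In both cases there are points $x$
arbitrarily close to $x_0$ with $\tau'(x)>0$. At $(\tau(x),x)$ we have
$\partial_x \phi=-\tau' \partial_t \phi<0$. So $x$ gives a periodic
orbit of $R_{\tau(x)}$ with multiplier in $(0,1)$.
\end{proof}

\begin{thm} \label{count}
Let $K$ be a cut and let $X=\overline \C \setminus K$. Consider the
regular cycles of ends of $X$, the attracting and irrationally
indifferent cycles in $X$, and the cycles of attracting petals at
parabolic points of $X$. One can assign to these objects pairwise
distinct critical values of $R$ lying in $X$. The value assigned to a
cycle of ends lies in a component of $X$ which has one of those ends.
\end{thm}

\begin{proof}
Mark finitely many of the objects. By Lemmas \ref{tame} and \ref{lock},
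there is a single $t$ for which each of them gives an attractor of the
tame perturbation $R_t$. The basins are disjoint, so Lemma \ref{fatou}
gives distinct critical values. They lie where claimed, because the
component of $Y$ with a given marked end is contained in the component
of $X$ with that end. In particular there are at most $2d-2$ objects,
and we may mark all of them.
\end{proof}

\subsection{Curves}

Two rotation curves which meet are equal, since a common iterate of $R$
acts minimally on both. The image of a rotation curve is a rotation
curve. The image of a Herman curve is a Herman curve, since $R$ permutes
the boundary components of rotation domains.

Choose finitely many cycles of Herman curves and of Herman rings, say
$N \geq 1$ in all. In each chosen cycle of rings pick one cycle of
rotation curves, which we call core curves. Let $\Gamma$ be the union of
the chosen Herman curves and core curves, and let
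$X=\overline \C \setminus \Gamma$. Then $\Gamma$ is a finite union of
disjoint Jordan curves, and $R:\Gamma \to \Gamma$ is a homeomorphism
without periodic points.

By Carath\'eodory's Theorem, the ends of $X$ are the sides of the curves
of $\Gamma$, and a neighborhood of an end in $\hat X$ is a one-sided
neighborhood of the curve. We identify a side with the orientation of
the curve which has that side on its left. In this way $R$ permutes the
sides. The return map to a curve has no fixed point, so it preserves
orientation. Hence there are $2N$ cycles of sides.

\begin{lemma} \label{iscut}
The set $\Gamma$ is a cut.
\end{lemma}

\begin{proof}
We only have to rule out a component $U$ of $X$ contained in $F(R)$.
The components of $\partial U$ are curves of $\Gamma$.

If one of them is a core curve, then $U$ is one of the two halves of the
corresponding ring. The other component of $\partial U$ is then a
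boundary component of the ring. It is also a curve of $\Gamma$ in
$J(R)$, that is, a Herman curve. This is a contradiction.

Otherwise $\partial U$ consists of Herman curves, and $U$ is a component
of $F(R)$. Let $R^p$ fix all sides. Near a point of $\partial U$ which
is not critical for $R^p$, this map sends points of $U$ to points of
$U$. Thus $R^p(U)=U$. The proper map $R^p:U \to U$ is injective on
$\partial U$. Counting the preimages of a point of $U$ close to a
regular value in $\partial U$, we see that it has degree one. So $U$ is
a rotation domain, which again contradicts the definition of a Herman
curve.
\end{proof}

We now share the critical points on $\Gamma$ between the sides. Let
$\gamma$ be an oriented rotation curve and let $c \in \gamma$ have local
degree $k \geq 1$. By the Schoenflies Theorem there are oriented
topological charts at $c$ and $R(c)$ in which $R$ is
$\zeta \mapsto \zeta^k$ and $R(\gamma)$ is the real line. The preimage
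of the real line consists of $2k$ rays. Since $R|\gamma$ is injective,
$\gamma$ follows two of them, one over each half of the line. So the
number of sectors to the left of $\gamma$ is odd, say $2w+1$, and the
first and last of them are mapped to the left of $R(\gamma)$.

We call $w$ the \emph{weight} of the side at $c$. The weights of the two
sides at $c$ add up to $k-1$. (The two numbers $w+1$ are the inner and
outer criticalities of \cite{L2}.) The weight of a cycle of sides is the
sum of the weights of its sides at all points.

\begin{lemma} \label{weight}
A cycle of sides of weight zero is a regular cycle of ends of $X$.
\end{lemma}

\begin{proof}
Let $S$ be a side in the cycle. At each point of $S$, the map $R$ gives
a local homeomorphism of $\hat X$, taking $S$ to the next side. It is
bijective from $S$ to that side. By compactness it is a homeomorphism
between neighborhoods of the two sides.
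\end{proof}

Let $N_0$ and $N_1$ be the numbers of cycles of sides of zero and of
positive weight. Let $\kappa$ be the number of critical points on
$\Gamma$, with multiplicity, and let $V$ be the set of critical values
in $X$. The weights of all cycles add up to $\kappa$, and a critical
point on $\Gamma$ has its image on $\Gamma$. All periodic points lie in
$X$. So Theorem \ref{count} and Lemmas \ref{iscut} and \ref{weight} give
\begin{equation} \label{chain}
N_0+N_1=2N, \qquad N_1 \leq \kappa, \qquad
\nper(R)+N_0 \leq \# V \leq 2d-2-\kappa.
\end{equation}
The two parts of Theorem \ref{main} follow from this.

\begin{cor} \label{first}
We have $\nper(R)+2\nring(R)+2\ncurve(R) \leq 2d-2$.
\end{cor}

\begin{proof}
By (\ref{chain}), $\nper(R)+2N \leq 2d-2$ for every choice of
$N \geq 1$ cycles. If there are neither Herman rings nor Herman curves,
the statement is Shishikura's inequality \cite{Sh}.
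\end{proof}

\begin{cor} \label{second}
We have $\nring(R)+\ncurve(R) \leq d-2$.
\end{cor}

\begin{proof}
Otherwise we can take $N=d-1$, and (\ref{chain}) forces $N_1=\kappa$ and
$N_0=\# V$. So each cycle of sides has weight $0$ or $1$, and Theorem
\ref{count} assigns every element of $V$ to a cycle of weight $0$.

Call a component of $X$ a leaf if it has only one end. Leaves are Jordan
domains, and an innermost curve of $\Gamma$ bounds one. Let $D$ be a
leaf and let $S$ be its end. A critical value in $D$ can only be
assigned to the cycle of $S$. So $D$ contains at most one critical
value, and none if that cycle has weight $1$. Let $S'$ be the side
preceding $S$, let $\gamma'$ be its curve, and let $D'$ be the component
of $\overline \C \setminus \gamma'$ on the side $S'$. We claim that $R$
maps $D'$ onto $D$. (For core curves, compare \cite{FSY}, Lemma 2.1.)

Suppose that the cycle has weight $0$. Some component $\Omega$ of
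$R^{-1}(D)$ contains a collar of $S'$. It is disjoint from $\gamma'$, so
$\Omega \subset D'$. As $D$ contains at most one critical value,
$\Omega$ is simply connected. Therefore $\Omega=D'$.

Suppose that the cycle has weight $1$. Choose $c \in \gamma'$ such that
$S'$ has weight zero at all other points. A thin one-sided neighborhood
of the arc $\gamma' \setminus \{c\}$ in $D'$ is connected and is mapped
into $D$. Let $\Omega$ be the component of $R^{-1}(D)$ containing it.
There is no critical value in $D$, so $R:\Omega \to D$ has a conformal
inverse $\varphi$. The cluster set of $\varphi$ at $y \in \partial D$ is
connected and lies in the finite set $R^{-1}(y)$. So $\varphi$ extends
continuously to $\overline D$, and the extension is injective because
$R \circ \varphi$ is the identity. We have $\varphi(R(x))=x$ on
$\gamma' \setminus \{c\}$, hence on $\gamma'$. Thus $\Omega$ is a Jordan
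domain bounded by $\gamma'$, and again $\Omega=D'$.

This proves the claim. Since $R(\Gamma)=\Gamma$, it follows that $D'$ is
disjoint from $\Gamma$, so $D'$ is a leaf. Going backwards around the
cycle of $S$, we find $R^p(D)=D$ for some $p \geq 1$. By Montel's
Theorem $D \subset F(R)$, which contradicts Lemma \ref{iscut}.
\end{proof}

\begin{rem}
Theorem \ref{count} needs neither local connectivity nor irrational
rotation numbers. For instance, suppose that $R$ permutes the components
of a cut, that $R$ is injective near each of them, and that each has
exactly two complementary domains, as a pseudo-circle does. Then every
end belongs to a regular cycle. So the number of cycles of components is
at most the number of critical values outside the cut.
\end{rem}

\appendix

\section{Appendix: rational maps with many Herman curves}

A rational map cannot preserve two disjoint round circles, since it
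would commute with the product of the two reflections, which has
infinite order. A meromorphic function on $\C^*$ can. We construct one
with an infinite sequence of invariant critical circles, and then remove
its essential singularities by surgery.

For $h>0$ let
$$
p_h(x)=\sum_{n \in \Z} \frac {1} {2h \cosh(\pi(x+n)/h)}.
$$
This is an even meromorphic function with $p_h(x+1)=p_h(x)$ and
$p_h(x+ih)=-p_h(x)$. Its poles are the points of $\Z+ih(\Z+1/2)$. They
are simple, with residues $\pm 1/(2\pi i)$. On $\R$ the function $p_h$
is positive, and its $k$-th Fourier coefficient is
$1/(2\cosh(\pi hk))$. For $0 \leq s \leq 1/2$ and $x \in \R$ put
$$
\delta_{h,s}(x)=\int_{x-s}^{x+s} p_h(y)\,dy, \qquad
g_{h,s}(x)=x+\delta_{h,s}(x).
$$
The function $\delta_{h,s}$ is even and $1$-periodic in $x$. It
increases strictly with $s$, from the constant $0$ to the constant
$1/2$.

\begin{lemma} \label{critical}
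For each irrational $\theta \in (0,1/2)$ there are $h>0$ and
$s \in (0,1/2)$ such that $g_{h,s}$ is a homeomorphism with rotation
number $\theta$ and with a critical point.
\end{lemma}

\begin{proof}
Let $T$ be the set of $h>0$ such that, for some $s$, we have
$g_{h,s}' \geq 0$ and $g_{h,s}$ has rotation number $\theta$. It is
closed in $(0,\infty)$. For large $h$, the function $p_h$ is close to
$1/2$, so all the $g_{h,s}$ are diffeomorphisms. Their rotation numbers
run from $0$ to $1/2$, so $h \in T$.

Suppose that $h_k \in T$ tend to $0$, with corresponding parameters
$s_k \to s$. The derivative of $\delta_{h_k,s_k}$ is odd and at least
$-1$, so these functions are $1$-Lipschitz. A subsequence converges
uniformly. As $h \to 0$, the measure $p_h(y)\,dy$ tends to half the
counting measure on $\Z$. So the limit function takes only the values
$0$ and $1/2$ outside $\pm s+\Z$. By continuity it is the constant $0$
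or $1/2$, which is incompatible with the rotation number $\theta$.

Thus $T$ has a least element $h$. Let $s$ be a corresponding parameter;
clearly $0<s<1/2$. Suppose that $g_{h,s}$ is a diffeomorphism. Then so
are the maps with nearby parameters. By strict monotonicity, for small
$\eta>0$ the rotation numbers of $g_{h,s-\eta}$ and $g_{h,s+\eta}$ lie
on opposite sides of $\theta$. This persists when $h$ decreases
slightly, contradicting its minimality.
\end{proof}

Fix a quadratic irrational $\theta \in (0,1/2)$, and take $h$ and $s$
from Lemma \ref{critical}. Since $2\pi i p_h$ has residues $\pm 1$, the
function $P(x)=\exp(2\pi i \int_0^x p_h)$ is meromorphic on $\C$. It
satisfies $P(x+1)=-P(x)$, and $P(x)P(x+ih)$ is constant. So the quotient
$Q(x)=P(x+s)/P(x-s)$ satisfies
$$
Q(x+1)=Q(x), \qquad Q(x+ih)=1/Q(x), \qquad
Q|\R=\exp(2\pi i \delta_{h,s}).
$$
Define a meromorphic function $f$ on $\C^*$ by
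$$
f(e^{2\pi i x})=e^{2\pi i x}Q(x).
$$
Each circle $C_j=\{|z|=e^{-2\pi jh}\}$, $j \in \Z$, is invariant. In the
angular coordinate, $f|C_j$ is $g_{h,s}$ for even $j$, and
$x \mapsto x-\delta_{h,s}(x)=-g_{h,s}(-x)$ for odd $j$. So it is an
analytic homeomorphism with rotation number $\pm\theta$ and with a
critical point. At such a point the local degree is odd, and both sides
have the same positive weight. Between consecutive circles, $f$ has
exactly one pole, which is simple.

\begin{lemma} \label{both}
An invariant rotation curve $\gamma$ of a rational map $R$ is a Herman
curve if both of its sides have positive weight.
\end{lemma}

\begin{proof}
By minimality, $\gamma$ lies in $F(R)$ or in $J(R)$. In the first case
it would lie in a rotation domain, which cannot contain a critical
point. So $R^{-1}(\gamma) \subset J(R)$, and by assumption this set
meets every collar of both sides. A rotation domain having $\gamma$ as a
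boundary component would contain such a collar.
\end{proof}

\begin{thm} \label{example}
For every $d \geq 3$ there is $R \in \Rat_d$ with two invariant Siegel
disks and $d-2$ nested invariant Herman curves, which are quasicircles.
For this map (\ref{fs}) and (\ref{dtwo}) are equalities.
\end{thm}

\begin{proof}
We use the Douady--Ghys surgery (\cite{D}, \cite{G}; see also
\cite{BF}). Let $m=d-2$, let $A$ be the closed annulus between $C_0$ and
$C_{m+1}$, and let $D_0 \ni 0$ and $D_\infty \ni \infty$ be the
complementary disks. By the Herman--\'Swi\c{a}tek Theorem (\cite{H2},
\cite{Sw}), an analytic circle homeomorphism whose rotation number has
bounded type is quasisymmetrically conjugate to a rotation. This applies
to every $f|C_j$. Extend the conjugacies on $\partial A$ to
quasiconformal maps of $D_0$ and $D_\infty$ onto the unit disk, sending
$0$ and $\infty$ to the center. Let $\tilde f$ be $f$ on $A$, and the
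corresponding conjugate of a rotation on each of the two disks.

The map $\tilde f$ is quasiregular. The preimages of $\infty$ are
$\infty$ itself and the $m+1$ poles in $A$, all simple. So the degree is
$m+2=d$. The two disks are invariant and carry an invariant conformal
structure of bounded dilatation. Pull it back by the first entry map to
the disks, and use the standard structure elsewhere. Since $f$ is
holomorphic on $A$, this gives an invariant structure of bounded
dilatation on the sphere. If $\Phi$ is a quasiconformal map integrating
it, then $R=\Phi \circ \tilde f \circ \Phi^{-1}$ is rational.

The points $\Phi(0)$ and $\Phi(\infty)$ are centers of Siegel disks. The
curves $\gamma_j=\Phi(C_j)$, $1 \leq j \leq m$, are Herman curves by
Lemma \ref{both}.
\end{proof}

It remains to avoid round circles. For odd $d$, and only there, we use
the following two results.

\begin{itemize}
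\item (Lim \cite{L3}, Corollary B.) Let a holomorphic map restrict to a
homeomorphism of a quasicircle, with quadratic irrational rotation
number and a single critical point, at which both weights are positive.
Consider the nearby holomorphic maps, on a thin neighborhood of the
curve, which still have a single critical point. Those having an
invariant quasicircle of the same kind, with the same rotation number
and weights, form a complex submanifold of codimension at most one, over
which the quasicircle moves holomorphically. By \cite{P}, these
quasicircles are rotation curves.
\item (McMullen \cite{Mc}.) Apart from flexible Latt\`es maps, only
finitely many conjugacy classes in $\Rat_d$ can share the same
multipliers in every period.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $R$ be the map just constructed. By Theorem \ref{main},
$\gamma_1,\dots,\gamma_m$ are all of its Herman curves. If $\gamma_j$ is
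round, the reflection in $\gamma_j$ commutes with $R$. It permutes the
Herman curves and exchanges the sides of $\gamma_j$, so $j-1=m-j$. This
is impossible for even $d$.

Let $d$ be odd. Each $\gamma_j$ carries a critical point of multiplicity
at least two. Each of $\Phi(C_0)$ and $\Phi(C_{m+1})$ carries a critical
point too, since its side facing $\Phi(A)$ has positive weight. This
accounts for all $2m+2=2d-2$ critical points. So each $\gamma_j$
contains exactly one, and it is double.

Near $R$, the persistence of the double critical points is described by
$m$ holomorphic equations. By Lim's result, at most $m$ more equations
ensure that the curves persist with their weights. We obtain an analytic
subset of a neighborhood of $R$ in $\Rat_d$, of dimension at least
$2d+1-2m=5$. Let $Z$ be a connected complex manifold of dimension at
least $5$ contained in it. By Lemma \ref{both}, each map in $Z$ has $m$
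invariant Herman curves. It has an infinite critical orbit, so it is not
a Latt\`es map.

Suppose that every map in $Z$ preserves a round circle. Then each
commutes with a reflection, so the elementary symmetric functions of the
multipliers of any given period are real on $Z$. Being holomorphic, they
are constant. By McMullen's result, $Z$ is contained in finitely many
conjugacy classes, each of dimension $3$. This contradiction shows that
some map in $Z$ preserves no round circle.
\end{proof}

Our counting argument needs the invariant set to have finitely many
components, since the attractors are created on periodic ends. It says
nothing about the following question.

\begin{problem}
Is there a bound, depending only on $d$, for the number of minimal
invariant Cantor sets of $R \in \Rat_d$ on which $R$ is not uniformly
expanding?
\end{problem}

\end{document}
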